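\documentclass[12pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{thmA}{Theorem 7A}
\newtheorem*{thmB}{Theorem 7B}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\E{\mathbb E}
\def\cE{\mathcal E}\def\sC{\mathsf C}\def\vs{\varsigma}
\def\Ent{\operatorname{Ent}}\def\tr{\operatorname{tr}}
\def\dist{\operatorname{dist}}\def\diam{\operatorname{diam}}

\title{\bf A staircase of first-order phase transitions\\ for hard disks in a weak periodic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study identical hard disks of diameter $D$ in $\R^2$, placed in a $\Z^2$-periodic field with one non-degenerate minimum per period. The field may be arbitrarily weak. For every large $D$ we prove that the pressure, as a function of the fugacity $u$, has at least $D^a$ points of non-differentiability, where $a>0$ is an absolute constant. For $D^{1.005}\le\ln u\le D^{1.01}$ the density is locked, up to a stretched-exponential error, at a value $1/N$, where $N$ is the index of a sub-lattice of $\Z^2$. It passes between such values by jumps. The competing phases are not related by a symmetry, and we use no polymer expansion for them.
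\end{abstract}

\section{Introduction}

The hard-core (HC) model describes identical balls which are forbidden to overlap. We take its continuous planar version and add a periodic one-body field. A set $\phi\subset\R^2$ is an \emph{admissible configuration} (AC) if its points, called particles, are at mutual distances at least $D$. A finite AC has the energy
\begin{equation}
H(\phi)=-(\ln u)\,\sharp(\phi)+\sum_{x\in\phi}W(x),
\end{equation}
where $u>0$ is the fugacity and $W$ is a $\Z^2$-periodic Borel function. Partition functions and Gibbs measures are defined with respect to the Lebesgue--Poisson measure. A Gibbs measure is \emph{periodic} if it is invariant under a finite-index subgroup of $\Z^2$. The pressure $\Pi$ is a convex function of $\ln u$, and its derivative $\Pi'$ in $\ln u$ is the particle density. A \emph{first-order phase transition} is a jump of $\Pi'$.

Two extreme choices of $W$ are classical. For $W=0$ we have the hard-disk gas. The existence of a phase transition for hard spheres is open in $\R^d$ for all $d\ge2$; it has recently been proved in the hyperbolic plane \cite{BMP}. In $\R^2$ translation symmetry is never broken \cite{Ri}, and orientational order is known only when a lattice structure is imposed \cite{Ga}.

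If instead $e^{-W}$ degenerates into point masses on a lattice, we obtain the lattice HC model. Following Dobrushin \cite{Do}, non-uniqueness of Gibbs measures has been proved for many such models \cite{JL,HJ}. Mazel, Stuhl and Suhov established it for all non-sliding $D$ on planar lattices \cite{MSS2}, and for several families of $D$ on $\Z^3$ by using Kepler's conjecture \cite{MSS1}. In these results the fugacity is so large that almost all particles are frozen in a densest packing, and no singularity of the pressure is located. The authors of \cite{MSS1} name the phase diagram for all $u$ and $D$ as the underlying goal. They also expect that, among competing symmetry classes of sub-lattices, a single class dominates at large $u$.

The present paper takes up the competition between sub-lattices in a regime where the particles move continuously and the lattice survives only as a weak field. With $\|x\|=\dist(x,\Z^2)$ and $a=10^{-7}$, we assume that
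\begin{equation}\label{W}
D^{-a}\|x\|^2\le W(x)\le D^a\|x\|.
\end{equation}
For large $D$ this covers any fixed $C^2$ field whose minimum $0$ is non-degenerate and is attained exactly on $\Z^2$. It also covers $\varepsilon(2-\cos2\pi x_1-\cos2\pi x_2)$ for $D^{-a}\le\varepsilon\le1$, so the amplitude may tend to zero.

Our main result, Theorem 7B, says that for $D\ge D_0$ and $D^{1.005}\le t\le\frac12D^{1.01}$ \emph{every interval $t\le\ln u\le(1+D^{-a})t$ contains a first-order phase transition}. It rests on Theorem 7A, which describes all periodic Gibbs measures in this range: each of them lives on shifted sub-lattices of $\Z^2$, and a sub-lattice of index $N$ carries the density $1/N+O(e^{-D^a})$. Thus the winning sub-lattice changes many times as $u$ grows.

The mechanism is as follows. Near close packing the disks form a triangular crystal whose preferred spacing decreases with $u$. A large triangular lattice can always be rotated so that it almost fits into $\Z^2$. Hence the crystal can sit in the wells of $W$ at a negligible elastic price, whatever its spacing. Once it does so, its density is the reciprocal of an integer and cannot vary continuously.

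Locking on a substrate is familiar in physics \cite{NH,PT}; for simulations of hard disks in a periodic field see \cite{SSN}. Rigorous first-order transitions in the continuum are known for the Widom--Rowlinson model \cite{Ru}, for Kac interactions \cite{LMP}, for saturated interactions \cite{DR}, and for a specially constructed pair potential \cite{OA}. We know of no published proof of a density jump for identical hard disks in a periodic field of any strength.

The usual tool for phases unrelated by symmetry is the Pirogov--Sinai (PS) theory \cite{PS,Za,BKL}. It needs a convergent expansion, or comparable control, inside each phase. We have none, since neighboring disks interact strongly at all fugacities in question. As in \cite{Za}, we bound the partition function of \emph{every} phase, stable or not, by the true pressure plus a boundary term. The new step is how this bound is obtained. We cover a torus by random copies of a given region, as in Matheron's dead leaves model \cite{Ma}. We then apply an entropy inequality of Shearer's type \cite{CGFS} and repair the seams by a local contraction. The averaging by convexity in Section 3 is in the spirit of the theory of gradient models \cite{Sh}.

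The transitions found here are between two solids. The following questions are not answered in this paper, nor are the questions on $\Z^3$ listed in \cite{MSS1}.
\begin{description}
\item{1)} Is there a phase transition for $W=0$?
\item{2)} Does Theorem 7B hold in $\R^3$? The layered degeneracy of dense packings, cf.\ \cite{MSS1}, obstructs our repair of seams.
\item{3)} Does the lattice HC model with large $D$ have a density jump?
\item{4)} Does a given shifted sub-lattice carry at most one periodic Gibbs measure?
\end{description}

The paper has seven sections and an appendix. Section 2 introduces a local form of the energy. Section 3 estimates the pressure, and Section 4 describes configurations of low cost. Section 5 contains the bound on partition functions, and Section 6 the Peierls bound. The theorems are proved in Section 7. Appendix A supplies the commensurate sub-lattices.

\section{The HC model: scales, local energy and gaps}

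In Sections 2--6 all lengths are divided by $D$. The disks then have diameter $1$, the field is $W_D(x)=W(Dx)$, and its wells form the lattice $D^{-1}\Z^2$. Put $v_0=\sqrt3/2$ and define $p,\beta$ by
\begin{equation}\label{p}
uD^2=p^2e^{v_0p},\qquad p=\beta D.
\end{equation}
We assume that $D^{1/300}\le\beta\le D^{1/90}$. Displacements of particles are written as $w/p$. In terms of $w$, typical gaps between disks are of order $1$, and the distance between wells is $\beta$.

Our scales are collected in Table 1. They satisfy $\ln p\le L$, $r^2\le\beta$ and $R\le D^{1/80}$. The letters $c,C$ denote positive absolute constants, and $D$ is always large enough. We write $|S|$ for area or cardinality, and $S^-$ for the set of points of $S$ at distance more than $4$ from its complement.

\begin{table}[ht]\centering
\begin{tabular}{|l|l|}\hline
$L=D^a$, \ $J=L^{100}$, \ $K=J^3$, \ $n=\lceil K^3\rceil$ & large parameters\\ \hline
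$\delta=K^{-2}$, \ $\kappa=1/n$, \ $\vs=D^{-1/2}$ & tolerances\\ \hline
$r\in[n^5,n^5+1]$ with $rD\in\Z$ & side of a small square\\ \hline
$R\in[K\beta,2K\beta]$ with $R/r\in\Z$ & side of a block\\ \hline
$\tau=J\beta^2$ & cost of a bad block\\ \hline
$T_0=L^{10}r$ & least radius of a repair\\ \hline
\end{tabular}
\caption{\bf The scales.}
\end{table}

For a particle $x\in\phi$, let $\sC(x)$ be the part of its Voronoi cell within distance $1$ of $x$.

\begin{lemma}\label{cell}
We have $\eta:=|\sC(x)|-v_0\ge0$. If $\eta\le c$, then exactly six other particles lie within distance $3/2$ of $x$. They are within $C\eta$ of the vertices of a regular hexagon with center $x$ and side $1$.
\end{lemma}

\begin{proof}
It is classical that $\eta\ge0$, with equality only for the regular hexagon \cite[Ch.~III]{FT}. By compactness, for small $\eta$ there are six neighbors close to such a hexagon. Let their distances from $x$ be $1+d_i$, and put $d=\max d_i$. By admissibility, each of the six angles at $x$ is at least $\pi/3-Cd$. The angles sum to $2\pi$, so each is $\pi/3+O(d)$. Therefore $\eta=\frac1{2\sqrt3}\sum d_i+O(d^2)$, and $d\le C\eta$.
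\end{proof}

The role of the m-potential of \cite{MSS1} is played by
$$
\cE_0(S)=p\sum_{x\in\phi\cap S}\big(|\sC(x)|-v_0\big)+p\,\Big|S\setminus\bigcup_{x\in\phi}\sC(x)\Big|,\qquad
\cE(S)=\cE_0(S)+\sum_{x\in\phi\cap S}W_D(x).
$$
These are non-negative and additive in $S$. They depend only on the particles within distance $2$ of $S$. A modification of $\phi$ in $S^-$ changes $\cE(S)$ by the same amount as it changes $-v_0p\,\sharp(\phi)+\sum W_D$. So the model is equivalent to the one with energy $\cE$ and reference measure $\lambda=\sum_j\frac{p^{2j}}{j!}dx_1\cdots dx_j$, restricted to ACs. In particular,
\begin{equation}\label{P}
D^2\Pi=p+P,\qquad P=\lim_{\Delta\uparrow\R^2}\frac1{|\Delta|}\ln\int e^{-\cE(\Delta)}d\lambda .
\end{equation}
The limit along squares is uniform in the boundary condition, and tori give the same value. Entropies $\Ent$ are taken relative to $\lambda$. A square of side $1/2$ holds at most one particle, so
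\begin{equation}\label{crude}
\lambda(\text{ACs in }S)\le\exp\big(CL\cdot\sharp\{\text{unit squares of }\Z^2\text{ meeting }S\}\big).
\end{equation}

Let $\Gamma$ be a congruent copy of the unit triangular lattice, with bond vectors $e_1+e_2+e_3=0$. For a field $w:\Gamma\to\R^2$ put $w_i=e_i\cdot w$ and $\nabla_iw(y)=w(y+e_i)-w(y)$. The numbers $g_i=\nabla_iw_i$ are the \emph{gaps} of $w$; there is one for each bond. They vanish for infinitesimal rigid motions, that is, for affine fields with antisymmetric linear part.

\begin{lemma}\label{patch}
Let $S$ be a square of side $\ell\in[r/2,30R]$ with $E:=\cE_0(S)\le R^3$. Then in $S^-$ the AC $\phi$ coincides with a set $\{y+w(y)/p:y\in\Gamma\}$, where $|w|\le C\ell^2(1+E)$. There, a bond with gap $g$ has length $1+(g+O(\vs))/p$, and
\begin{equation}\label{lin}
g\ge-\vs,\qquad p\big(|\sC(x)|-v_0\big)=\frac1{2\sqrt3}\sum_{\text{\rm bonds at }x}g+O(\vs).
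\end{equation}
\end{lemma}

\begin{proof}
An empty disk of radius $2$ in $S$ would cost $cp>E$. Lemma \ref{cell} applies to each particle in $S$, with $\eta\le E/p$. Fit $\Gamma$ to the hexagon of a particle near the center, and follow the bonds. Neighboring hexagons share a triangle. So after $j$ steps the bond directions have drifted by at most $CjE/p$, and the positions by at most $Cj^2E/p$. Every relevant site is reached in $C\ell$ steps. Two particles so close to one site coincide, and there is no room for further particles. The rest is Taylor's formula, since $|w|^2/p\le CR^{10}/D\ll\vs$.
\end{proof}

The hard core turns integral bounds on $w$ into pointwise ones.

\begin{lemma}\label{sup}
If the gaps of $w$ are at least $-s$ in the disk of radius $3m$ about $y$, where $m\ge1$ and $s\ge0$, then
$$|w(y)|\le C\Big(m^{-2}\sum|w|+m^{-1}\sum|g|+ms\Big),$$
with the sums taken over this disk.
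\end{lemma}

\begin{proof}
For $y'=y+je_1$ with $1\le j\le m$ we have $w_1(y)\le w_1(y')+ms=-w_2(y')-w_3(y')+ms$. For $i=2,3$ and $1\le k\le m$,
$$|w_i(y')|\le|w(y'+ke_i)|+\sum_{0\le l<m}|g_i(y'+le_i)|.$$
Average over $j$ and $k$. Taking $j<0$ bounds $w_1(y)$ from below, and $w_2$ is treated in the same way.
\end{proof}

\section{The pressure and the cost of a square}

Consider the rhombus $\Omega=\{ie_1+je_2:0\le i,j\le n\}$. Its shifts tile $\Gamma$, and a bond from an interior site stays in $\Omega$. Given values $f$ on the boundary of $\Omega$, let $e^{F_t(f)}$ be the Lebesgue measure of the set of interior values for which all gaps in $\Omega$ are at least $-t$. By the Brunn--Minkowski inequality, $F_t$ is concave. It does not change when an infinitesimal rigid motion is added to $f$. Identifying a matrix with linear boundary values, set
$$\sigma=\sup\big\{n^{-2}F_\kappa(A)-v_0\tr A:\ A=A^{\rm T},\ |A|\le L^3\big\}.$$
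Note that $\sigma$ does not depend on $u$. Along a row in direction $e_i$ the component $w_i$ drops by at most $\kappa$ per step. Hence a field counted in $F_\kappa(A)$ satisfies $|w(\xi)-A\xi|\le CL^3n$. This bound and the choice $A=I$ show that $-C\le\sigma\le CL$.

We tile the plane by \emph{small squares} $Q$ of side $r$, and write $Q^\circ$ for the concentric square of side $r-20$.

\begin{proposition}\label{hom}
We have $|P-\sigma/v_0|\le\delta$, and
$$Z_Q:=\int_{\phi\subset Q}e^{-\cE_0(Q^-)}d\lambda\le e^{(P+2\delta)r^2}.$$
\end{proposition}

\begin{proof}
Since $e^{Pr^2}\le Z_Q$, it suffices to prove that $P\ge\sigma/v_0-\delta$ and $\ln Z_Q\le(\sigma/v_0+\delta)r^2$.

\emph{The lower bound.} Take $A$ within $\kappa$ of attaining the supremum. By Lemma \ref{comm} there is a rotation $O$ such that the vectors $O\big(e_j+(Ae_j+2\kappa e_j+\epsilon_j)/p\big)$, $j=1,2$, lie in $D^{-1}\Z^2$, with $|\epsilon_j|\le\kappa/100$. Place one particle near each site $\xi$ of the lattice they generate, with displacement $Ov(\xi)/p$. On the boundaries of the rhombi let $|v|\le\kappa/10$. Inside each rhombus let $v=w-A\xi$, where $w$ is any field counted in $F_\kappa(A)$.

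The projection of a bond on its direction $Oe_i$ is at least $1+(2\kappa-\kappa-\kappa/5-\kappa/50)/p>1$. So these configurations are admissible. By \eqref{W} the field contributes at most $CL^4n/\beta\le\kappa$ per particle. The area per particle is $v_0\big(1+(\tr A+O(\kappa))/p\big)$. Hence $v_0P\ge n^{-2}F_\kappa(A)-v_0\tr A-CL/n$, which is enough.

\emph{The upper bound.} By \eqref{crude}, the ACs with $\cE_0(Q^-)>L^2r^2$ contribute at most $e^{-L^2r^2/2}$. To the others we apply Lemma \ref{patch}, choosing $\Gamma$ from a net of $p^C$ positions. They contribute at most
$$e^{CLr}\max_\Gamma\int_{\mathcal K}e^{-\sum g/\sqrt3}\,dw .$$
Here $\mathcal K$ is the convex set of fields on $\Gamma\cap Q^\circ$ with $|w|\le r^5$, $g\ge-\vs$ and $\sum g\le CL^2r^2$. Let $\nu$ be the probability measure proportional to the integrand, and let $\bar w$ be its mean, with gaps $\bar g$. The logarithm of the integral equals $\Ent(\nu)-\sum\bar g/\sqrt3$.

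Put $k=n^4$ and $\chi(y)=\min\{1,(\dist(y,Q^c)-k)_+/k\}$. Then $|\chi|:=\sum_{y\in\Gamma}\chi(y)$ equals $(1+O(1/n))r^2/v_0$. Fix a tiling by rhombi $y+\Omega$ and condition on their boundaries. Each site on these boundaries, or within $3k$ of $\partial Q$, contributes at most $CL$ to the entropy. By Jensen's inequality,
$$\Ent(\nu)\le CLr^2/n+\sum_{y\ \rm in\ the\ tiling}\chi(y)F_\vs\big(\bar w(y+\cdot)\big).$$
Average over the $n^2$ tilings and use concavity again. With $\tilde w=|\chi|^{-1}\sum_y\chi(y)\bar w(y+\cdot)$ and its gaps $\tilde g$, this gives
\begin{equation}\label{avg}
\Ent(\nu)-\frac{\sum\bar g}{\sqrt3}\le CLr^2/n+|\chi|\Big(n^{-2}F_\vs(\tilde w)-\frac1{\sqrt3}\sum_{i=1}^3\tilde g_i(0)\Big).
\end{equation}

Near $\Omega$ we have $|\tilde g_i|\le CL^2$. Summation by parts gives $|\nabla_j\tilde g_i|\le CL^2/k$. Now $\nabla_j\nabla_1\tilde w_1=\nabla_j\tilde g_1$ and $\nabla_2\nabla_3\tilde w_1=-\nabla_3\tilde g_2-\nabla_2\tilde g_3$. Also, $\nabla_2$ is a combination of shifts of $\nabla_1$ and $\nabla_3$. So all second differences of $\tilde w_1$, and by symmetry of $\tilde w$, are at most $CL^2/k$. After subtracting an infinitesimal rigid motion we get $|\tilde w(\xi)-A\xi|\le CL^2n^2/k\le\kappa/10$ on $\Omega$, with $A$ symmetric and $|A|\le CL^2$. Thus $F_\vs(\tilde w)\le F_\kappa(A)$ and $\frac1{\sqrt3}\sum\tilde g_i(0)=v_0\tr A+O(\kappa)$. The right side of \eqref{avg} is therefore at most $(\sigma/v_0+CL/n)r^2$.
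\end{proof}

Call $Q$ \emph{hot} if $\cE_0(Q)>L^2r^2$. Call $Q$ \emph{tight} if $\cE_0(Q^-)\le L^2r^2$ and, for one of the three bond directions, the sum of $p(|x-x'|-1)$ over the bonds $xx'$ of this direction in $Q^\circ$ is at most $r^2/L^3$. The \emph{cost} of $Q$ is
$$X(Q)=\sum_{x\in\phi\cap Q}W_D(x)+\tfrac12\cE_0(Q)\,\mathbf 1(Q\text{ is hot})+r^2\,\mathbf 1(Q\text{ is tight and not hot}).$$
We extend $X$ additively to unions of small squares.

\begin{proposition}\label{tilt}
For a finite union $S$ of small squares and any AC outside $S$,
$$\int e^{-\cE(S)+X(S)}\lambda(d\phi_S)\le e^{(P+3\delta)|S|}.$$
\end{proposition}

\begin{proof}
We have $e^{-\cE(Q)+X(Q)}\le e^{-L^2r^2/2}+e^{-\cE_0(Q^-)}+e^{r^2}\mathbf 1(Q\text{ is tight})$, and the right side depends only on $\phi\cap Q$. The first two terms are covered by \eqref{crude} and Proposition \ref{hom}. For the third, use as coordinates the gaps in the tight direction and in one other direction, together with the initial values of the rows. The two families of gaps range over simplices, with sums at most $2r^2/L^3$ and $CL^2r^2$. So the tight ACs have measure at most $e^{CLr}(C/L)^{r^2}$. Since $P\ge-C$, the three integrals add up to at most $3e^{(P+2\delta)r^2}\le e^{(P+3\delta)r^2}$.
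\end{proof}

\section{Regular blocks and their sub-lattices}

Group the small squares into \emph{blocks} of side $R$. Two blocks are adjacent if they share a side or a corner, and $B^{(j)}$ is the union of the blocks within $j$ steps of $B$. A block is \emph{bad} if $X(B)>\tau$. It is \emph{regular} if $B^{(10)}$ contains no bad block.

A \emph{label} is a coset $\Lambda$ of a sub-lattice of $D^{-1}\Z^2$ generated by vectors $a_1+a_2+a_3=0$ with
$$|a_i|=1+s_i/p,\qquad L^{-4}\le s_i\le L^4.$$
There are at most $D^C$ labels. The \emph{cell} of a site $y\in\Lambda$ is its Voronoi cell in $\Lambda$. A configuration \emph{follows} $\Lambda$ on $A\subset\Lambda$ if the cell of each $y\in A$ contains exactly one particle $y+w(y)/p$, and $|w(y)|\le R/L^6$. In this case we define the \emph{envelope}
$$T_A(y)=\max\Big\{T_0,\ \max_{x\in A}\big(L^5|w(x)|-|x-y|/10\big)\Big\}.$$
It is $\frac1{10}$-Lipschitz and at most $R/L$. It equals $T_0$ at distance more than $10R/L$ from $A$.

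\begin{lemma}\label{reg}
For a regular block $B$ there is a unique label $\Lambda$ which $\phi$ follows on $A=\Lambda\cap B^{(4)}$ with
\begin{equation}\label{good}
\sum_{y\in A}|w(y)|\le L^{51}\beta^2R,\qquad\sum_{y\in\Lambda\cap B^{(5)}}T_A(y)\le L^{78}\beta^2R .
\end{equation}
Adjacent regular blocks have the same label.
\end{lemma}

\begin{proof}
We have $\cE_0(B^{(10)})\le C(L^2R^2+\tau)\le R^3$. So Lemma \ref{patch} gives a lattice $\Gamma$ and a field $w^0$, with gaps $g$. Let $X^*(S)$ be the total cost of the small squares within distance $3$ of $S$. By \eqref{lin}, for a square or disk $S\subset B^{(8)}$ of size $m\ge r$,
\begin{equation}\label{gsum}
\sum_S|g|\le C\big(L^2m^2+X^*(S)\big).
\end{equation}

\emph{Step 1: calm squares.} Cover $B^{(7)}$ by a grid of squares $S$ of side $m=\beta/L^4$, and let $jS$ denote concentric dilates. Call $S$ \emph{calm} if $X^*(9S)\le m^2/L^3$. We use the Korn--Poincar\'e inequality \cite[Ch.~II]{Te}: on a square of side $\ell$, a Lipschitz field $v$ satisfies $\int|v-\xi|\le C\ell\int|\nabla v+\nabla v^{\rm T}|$ for some infinitesimal rigid motion $\xi$. Apply it to the piecewise affine interpolation of $w^0$. Its symmetrized gradient on a triangle is a linear function of the three gaps. For calm $S$ we get $\sum_{7S}|w^0-\xi|\le CL^2m^3$. Then Lemma \ref{sup} gives $|w^0-\xi|\le CL^2m=C\beta/L^2$ on $3S$.

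Consider the affine map $f(y)=D(y+\xi(y)/p)$. By \eqref{W} and calmness, the mean of $\|f\|^2$ over $3S$ is at most $C/L^2$. Let $f'$ be the linear part of $f$. Averaging $\|f(y+je_i)-f(y)\|$ over $y\in S$ gives $\|jf'e_i\|\le C/L$ for all $1\le j\le m/2$. This forces $\|f'e_i\|\le C/(Lm)$. Consequently, on $3S$ the map $f$ is within $C/L$ of an affine map $f_S:\Gamma\to\Z^2$. For $y\in3S$, the point $f_S(y)/D$ is the well nearest to the particle indexed by $y$. So adjacent calm squares have the same $f_S$.

\emph{Step 2: the label.} At most $N_0=C\tau L^3/m^2=CJL^{11}$ squares are not calm, and $N_0\ll R/m$. Call a square \emph{exceptional} if its row and its column both contain a square which is not calm. There are at most $N_0^2$ exceptional squares. The others are calm and connected, so they share one map $f_S$. Put $\Lambda=f_S(\Gamma)/D$, and let $w/p$ be the displacement from $\Lambda$. Off the exceptional squares, $|w|\le C\beta/L$.

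The field $w-w^0$ is affine, so the gaps of $w$ are $g_i-s_i+O(\vs)$, where $1+s_i/p$ are the bond lengths of $\Lambda$. Summing these gaps along the rows of a calm square gives $|s_i|\le C(L^2+\beta/(Lm))\le CL^3$. Hence the gaps of $w$ are at least $-L^4$.

A straight line meets at most $CN_0$ exceptional squares. So a row of $\Gamma$ leaves them within $CN_0m$ steps in both directions. Therefore
\begin{equation}\label{wsup}
|w|\le C(\beta+N_0mL^4)\le CJL^{11}\beta\quad\text{on }B^{(6)}.
\end{equation}
Summing the gaps of $w$ along the rows of $B$, we find that $s_i$ differs from the mean of $g_i$ over $B$ by $O(JL^{11}/K)$. At most $\tau/r^2\ll R^2/r^2$ small squares in $B$ are hot or tight. So this mean is at least $cL^{-3}$. Thus $\Lambda$ is a label, and $\phi$ follows it.

\emph{Step 3: the mean displacement.} Off the exceptional squares, $W_D\ge|w|^2/(L\beta^2)$. By the Cauchy--Schwarz inequality and \eqref{wsup},
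$$\sum_{B^{(6)}}|w|\le CR\sqrt{L\beta^2\tau}+CN_0^2m^2JL^{11}\beta\le L^{51}\beta^2R .$$

\emph{Step 4: the envelope.} For $t=2^jT_0$, $j\ge0$, let $A_t=\{x\in A:t<L^5|w(x)|\le2t\}$. Then
$$T_A(y)\le T_0+\sum_t2t\,\mathbf 1\big(\dist(y,A_t)\le20t\big).$$
Take a maximal $t$-separated subset of $A_t$, with $N_t$ points. At each of them apply Lemma \ref{sup} and \eqref{gsum}, with $t/L^{10}\ge r$ in place of $m$ and with $s=L^4$. The terms of size $t/L^6$ are absorbed, and we obtain
$$t^3\le C\Big(L^{25}\sum|w|+tL^{15}X^*\Big)$$
in a disk of radius $3t/L^{10}$ about the point. These disks are far apart, and $t\le CJL^{16}\beta$ by \eqref{wsup}. Hence $N_tt^3\le CL^{76}\beta^2R$. There are at most $L$ values of $t$, and $T_0R\le\beta^2$. This proves \eqref{good}.

Finally, suppose that two labels satisfy the first bound in \eqref{good} on a common block. All but a small fraction of the particles in this block lie within $1/(4D)$ of a site of each label. The two sites then coincide. So the labels share an elementary triangle and are equal.
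\end{proof}

\section{Repair of seams and a bound on partition functions}

Fix a label $\Lambda$. In this section a set of sites also stands for the union of their cells. The first lemma is used on a large torus obtained from $\R^2$ by periods of $\Lambda$.

\begin{lemma}\label{repair}
Let $T$ be $\frac1{10}$-Lipschitz with $T_0\le T\le R/L$, and let $\Sigma\subset\Lambda$. Consider a configuration in which every pair at distance less than $1$ involves a particle in $\Sigma$. Suppose that within distance $R/100$ of $\Sigma$ it follows $\Lambda$, with $L^5|w|\le T$.

Then there is a set $M$ of sites, with $\Sigma\subset M\subset\bigcup_{y\in\Sigma}\{x:|x-y|\le2T(y)\}$, which has the following property. Keep the particles outside $M$ fixed, and let $M^+$ consist of the sites within distance $4$ of $M$. The admissible completions in $M$ with $\cE(M^+)\le CL^4|M|$ have $\lambda$-measure at least $e^{-L|M|}$.
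\end{lemma}

\begin{proof}
Choose a maximal subset of $\Sigma$ in which $|y-y'|\ge\frac14\min\{T(y),T(y')\}$ for $y\ne y'$. For each point $y_0$ of this subset take the lattice hexagon of sites within $\lceil T(y_0)\rceil$ steps of $y_0$. Let $M$ be the union of these hexagons; it contains $\Sigma$. Hexagons which meet or are adjacent have comparable sizes, and each has boundedly many such neighbors. Color the hexagons with a bounded number of colors so that neighbors differ.

Treat the colors $j=1,2,\dots$ in turn. In a hexagon of color $j$ redefine
$$w(y)=-\theta_j(y-y_0),\qquad\theta_j=C_1^jL^{-5},$$
where $C_1$ is a large absolute constant. The bond from $y$ to $y+a$, where $a=\pm a_i$, has length at least
$$1+\frac1p\Big(s_i+\frac a{|a|}\cdot\big(w(y+a)-w(y)\big)\Big).$$
Inside the hexagon the bracket is at least $L^{-4}-CL^{-5}$. If the bond leaves the hexagon, then $a\cdot(y-y_0)\ge T(y_0)/3$, because the sides are parallel to lattice rows. At this moment $|w(y+a)|\le C\theta_{j-1}T(y_0)$. So for large $C_1$ the bracket is at least $s_i$.

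For each bond touching $M$, apply this to the last hexagon which contains one of its ends. We conclude that every such bond ends up with length at least $1+L^{-4}/(2p)$. Hence each $w(y)$, $y\in M$, may vary independently in a disk of radius $L^{-4}/10$. This gives the bound on the measure.

A site of $M^+$ farther than $6$ from the boundaries of all hexagons carries energy at most $CL^4$. Near the boundary of a given hexagon there are at most $CT(y_0)$ sites, each with energy at most $CT(y_0)$. By bounded overlap, $\sum T(y_0)^2\le C|M|$.
\end{proof}

Let $U$ be a finite union of squares from a shifted block grid, and let $|\partial U|$ be its perimeter. Let $I$ be the set of sites of $\Lambda$ whose cells lie in $U$. An AC in $U$ is \emph{tame} if there are sets $I_1,I_2,\dots\subset I$, called \emph{islands}, with the following properties.
\begin{description}
\item{(i)} The islands are at distance at least $R$ from each other and from $U^c$, and $\sum(\diam I_l+R)^4\le|U|/R$.
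\item{(ii)} The AC follows $\Lambda$ on $A=I\setminus\bigcup I_l$.
\item{(iii)} The sum of $T=T_A$ over the sites within distance $R$ of $U$ is at most $L^{79}\beta^2|U|/R$.
\end{description}
Put $b=\sharp\{y\in\Lambda:\dist(y,\partial U)\le5T(y)\}$. Among the finitely many systems of islands we choose, by a fixed rule, one which minimizes $b$.

The next proposition replaces the polymer expansion. It involves the true pressure $P$, with no error in the volume term.

\begin{proposition}\label{leaves}
For every label $\Lambda$ and every $U$,
$$Z:=\int_{\rm tame}e^{-\cE(U^-)-L^5b}\,d\lambda\le\exp\big(P|U|+L^{84}\beta^2|\partial U|/R\big).$$
\end{proposition}

\begin{proof}
Particles outside $I$ affect neither the integrand nor tameness. We discard them, at the price of a factor $e^{CL|\partial U|}$. We may assume that $Z>0$. Let $\nu$ be the probability measure proportional to the integrand, and let $\phi_y$ be the configuration in the cell $c_y$ of $y$. Order $I$ and put
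$$\psi_y=\Ent\big(\phi_y\mid\phi_{y'},\,y'<y\big)-\nu\big(\cE(c_y\cap U^-)\big).$$
By the chain rule,
\begin{equation}\label{chain}
\ln Z+L^5\nu(b)=\sum_{y\in I}\psi_y .
\end{equation}

\emph{Step 1: the patchwork.} Take a large torus $\T$ with $|\T|$ sites of $\Lambda$ and partition function $Z_\T=\int e^{-\cE(\T)}d\lambda$. Drop on it independent, uniformly distributed lattice shifts $U_1,U_2,\dots$ of $U$, which we call \emph{leaves}. These shifts preserve $W_D$. Each leaf carries an independent sample of $\nu$, with its islands and its envelope $T^j$.

Assign each site to the first leaf whose copy of $I$ contains it. This divides $\T$ into \emph{pieces}, and the samples combine into a configuration $\phi^*$. The \emph{seam} $\Sigma_0$ consists of the sites within distance $6$ of a site of another piece.

Remove each island whose part in its own piece comes within $R/10$ of $\Sigma_0$. Refill this part by the sites of $\Lambda$, with $w=0$. Let $\Sigma$ be the union of $\Sigma_0$ and the refilled parts. By (i), the remaining islands, as far as they lie in their pieces, are farther than $R/100$ from $\Sigma$. Let $T^*$ be the envelope of the configuration outside them. Lemma \ref{repair}, with $T=T^*$, gives a set $M$.

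Define $\widehat M\supset M$ as the union of the disks of radius $2T^*(y)$ about $y\in\Sigma_0$, and of a disk of radius $\diam I_l+R$ about a point of each removed island $I_l$. Every connected component of $\widehat M$ meets $\Sigma_0$.

\emph{Step 2: entropy.} Condition on the positions of the leaves. There are at most $C^k$ possible pairs $(\widehat M,M)$ with $|\widehat M|=k$. So the Shannon entropy of $M$ is at most $C\,\E|\widehat M|$. Conditioning reduces entropy, and therefore $\Ent(\phi^*)$ is at least the sum, over all sites of $\T$, of the entropy terms in the corresponding $\psi_y$. Outside $M^+$ the energy of $\phi^*$ is the energy of the samples, and the omitted energy is non-negative. Thus, by \eqref{crude},
$$\sum_\T\psi_y\le CL\,\E|\widehat M|+\Ent\big(\phi^*_{\T\setminus M}\mid M\big)-\E\,\cE(\T\setminus M^+).$$
Given $M$, the configuration $\phi^*_{\T\setminus M}$ has the completions provided by Lemma \ref{repair}. By the Gibbs variational inequality, the last two terms sum to at most $\ln Z_\T+CL^4\,\E|M|$. The position of a site in the first leaf covering it is uniform on $I$. Averaging over the positions of the leaves, we get
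\begin{equation}\label{dl}
\frac1{|I|}\sum_{y\in I}\psi_y\le\frac{\ln Z_\T}{|\T|}+CL^4\,\frac{\E|\widehat M|}{|\T|}.
\end{equation}

\emph{Step 3: the size of $\widehat M$.} Call a leaf \emph{active} at $x$ if no earlier leaf covers all sites within $R/4$ of $x$. Any piece which comes this close to $x$ belongs to an active leaf. Since $U$ is made of squares of side $R$, one leaf covers these sites with probability at least $cq$, where $q=|I|/|\T|$. Consider a property of one leaf and its sample, having probability $\pi$. Summing a geometric series shows that the expected number of active leaves with this property is at most $C\pi/q$. For a property of two distinct leaves the bound is $C\pi/q^2$.

Suppose that $|x-y|\le2T^*(y)$ with $y\in\Sigma_0$. Then $|x-y|\le3T^*(x)$, and $y$ is within distance $10$ of $\partial U_i$ for a leaf $i$ active at $x$. Also $T^*(x)\le T^j(x)$ for an active leaf $j$ with $\dist(x,U_j)\le R$. Hence $\dist(x,\partial U_i)\le5T^j(x)$. The case $i=j$ has probability at most $C\nu(b)/|I|$. For $1\le t\le R$ at most $Ct|\partial U|$ sites lie within $t$ of $\partial U$. So by (iii) the case $i\ne j$ has probability at most $CL^{79}\beta^2|\partial U|/(R|I|)$.

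If an island of leaf $j$ is removed, it contains a site $x$ within $R/5$ of some $\partial U_i$, with both leaves active at $x$. By (i), $i\ne j$. The disks about removed islands therefore contribute at most
$$C|I|^{-2}R|\partial U|\ \nu\Big(\sum(\diam I_l+R)^4\Big)\le C|\partial U|/|I|$$
to $\E|\widehat M|/|\T|$.

Insert these bounds into \eqref{dl} and let the torus grow. Since $|P|\le CL$, we obtain
$$\sum_{y\in I}\psi_y\le P|U|+CL|\partial U|+CL^4\nu(b)+CL^{83}\beta^2|\partial U|/R .$$
Together with \eqref{chain} and $LR\le\beta^2$, this proves the proposition.
\end{proof}

\section{Contours and the Peierls bound}

A \emph{contour} is a connected component of the set of non-regular blocks. Its diameter is measured in steps between blocks. The \emph{hull} of a finite contour is its union with the finite components of its complement. The set of blocks outside a hull and adjacent to it is connected \cite[App.~B]{FV}, and it consists of regular blocks. Put $\tau'=\tau/2000$.

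\begin{proposition}[The Peierls bound]\label{peierls}
For a periodic Gibbs measure $\mu$ and $k\ge1$, the mean fraction of blocks lying in contours of diameter at least $k$ is at most $e^{-\tau'k}$.
\end{proposition}

\begin{proof}
Let $\Delta$ be a square of $\ell^2$ blocks. In this proof all blocks outside $\Delta$ are declared bad.

\emph{Step 1: exposing contours.} First \emph{expose} the unbounded contour and all contours of diameter at least $k$. Let $Y_0$ be the number of their blocks in $\Delta$. The components of the complement of the exposed contours are called \emph{regions}.

A region $V$ consisting of $|V|$ blocks is \emph{crowded} if, for some $j\ge0$, it contains more than $R^{-5}2^{-5j}|V|$ contours of diameter at least $2^j$. In that case expose all these contours, for the least such $j$. Repeat until no region is crowded, and let $Y$ be the final number of exposed blocks in $\Delta$. By construction, the hull of an unexposed contour contains no exposed one. We call the record of this procedure its \emph{outcome}.

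\emph{Step 2: the final regions are tame.} The \emph{sea} of a final region $V$ is $V$ without the hulls of its contours. It includes all boundary blocks of $V$. It is connected, because a path can be diverted around the maximal hulls. By Lemma \ref{reg} it has a single label.

For each maximal hull, take as an island the sites in those of its blocks which are more than three steps away from the sea. Let $\zeta\in r\Z^2\cap[0,R)^2$ and $U=V+\zeta$. The restriction of $\phi$ to $U$ is tame. Indeed, (i) holds because $V$ is not crowded, while (ii) and (iii) follow from Lemma \ref{reg}.

The envelope of this restriction is bounded by a function $\bar T$ independent of $\zeta$, namely the maximum of the envelopes of the sea blocks. For uniformly random $\zeta$, a site $y$ lies within $5\bar T(y)$ of a line of the shifted grid with probability at most $C\bar T(y)/R$. By \eqref{good}, the mean of $b$ over $\zeta$ is at most $CL^{78}\beta^2|\partial V|/R$. The perimeters of the regions sum to at most $4RY$. So there is one $\zeta$ for which $\sum_Vb\le CL^{78}\beta^2Y$.

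\emph{Step 3: the weight of an outcome.} Fix an outcome, the shift $\zeta$ and the labels. For given outcome there are at most $R^2D^{CY}$ choices of the last two. The set $S=\Delta\setminus\bigcup_V(V+\zeta)$ is a union of small squares, of area $YR^2$. It contains all bad blocks of the exposed contours in $\Delta$, so $X(S)\ge\tau(Y/441-C\ell)$.

We have $\cE(\Delta)\ge\cE(S)+\sum_V\cE((V+\zeta)^-)$. Integrate first over $\phi_S$, using Proposition \ref{tilt}. Then integrate over the shifted regions, using Proposition \ref{leaves}. Since $\delta R^2\le4\beta^2$, the integral of $e^{-\cE(\Delta)}$ over the ACs with a given outcome is at most
\begin{equation}\label{outcome}
\exp\big(P|\Delta|+L^{85}\beta^2Y-\tau Y/441+O(\ell)\big)\le\exp\big(P|\Delta|-4\tau'Y+O(\ell)\big).
\end{equation}
This holds for every AC outside $\Delta$. The constant in $O(\ell)$ may depend on $D$ and $u$.

\emph{Step 4: the sum over outcomes.} For a region $V$, let $\alpha(V)$ be the sum, over all possible continuations of the procedure in $V$, of $e^{-\tau'Y'}$, where $Y'$ is the number of blocks exposed in $V$. We show by induction on $|V|$ that $\alpha(V)\le e^{|\partial V|/R}$.

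An exposed block adds at most $4R$ to the total perimeter. The sum of $e^{-(\tau'-4)|\gamma|}$ over connected sets $\gamma$ of diameter at least $2^j$ containing a given block is at most $e^{-\tau'2^j/2}$. For $i>R^{-5}2^{-5j}|V|$ we have $\binom{|V|}i\le(eR^52^{5j})^i$. Hence
$$\alpha(V)\le1+e^{|\partial V|/R}\sum_{j\ge0}\sum_{i\ge1}\big(eR^52^{5j}e^{-\tau'2^j/2}\big)^i\le1+\tfrac12e^{|\partial V|/R}\le e^{|\partial V|/R}.$$

Multiply \eqref{outcome} by $e^{\tau'Y_0}$ and sum over the continuations. Each initial exposure is left with the factor $e^{-(3\tau'-4)Y_0}$. These factors sum to at most $e^{O(\ell)}(1+e^{-\tau'k})^{\ell^2}$. By \eqref{P}, the normalizing constant in the DLR equation for $\Delta$ is at least $e^{P|\Delta|-o(\ell^2)}$. Therefore
$$\mu\big(e^{\tau'Y_0}\big)\le\exp\big(\ell^2e^{-\tau'k}+o(\ell^2)\big).$$
A block of $\Delta$ which lies in a true contour of diameter at least $k$ is counted in $Y_0$. Apply Jensen's inequality and let $\ell\to\infty$.
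\end{proof}

\section{Locking of the density and first-order transitions}

We return to the original unit of length. We use the following standard facts \cite{Ge,Ru2}. Periodic Gibbs measures exist, and their ergodic components are Gibbs measures. The density of a periodic Gibbs measure lies between the one-sided derivatives of $\Pi$, and both endpoints are attained. Below, $D_0$ is an absolute constant.

\begin{thmA}
Let $D\ge D_0$, let $W$ satisfy \eqref{W}, and let $D^{1.005}\le\ln u\le D^{1.01}$. Under any periodic Gibbs measure, for almost every $\phi$ there is a coset $\Lambda$ of a sub-lattice of $\Z^2$, of finite index $N$, with the following properties.

{\rm(i)} The fraction of sites of $\Lambda$ with no particle within distance $D^{-a}$ is at most $D^{-a}$.

{\rm(ii)} The density of $\phi$ differs from $1/N$ by at most $\exp(-D^a)$.
\end{thmA}

\begin{proof}
By \eqref{p}, $\beta$ is in the range assumed in Section 2. We may assume that the measure is ergodic under a group of shifts which preserves the block grid. By Proposition \ref{peierls} there are no infinite contours. The hull of a contour of diameter $k$ has at most $Ck^2$ blocks. So almost surely every block lies in finitely many hulls, and the fraction of blocks lying in hulls is at most $\sum_kCk^2e^{-\tau'k}\le e^{-\tau'/2}$.

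The remaining blocks are regular and form a connected set. By Lemma \ref{reg} they have one label, which in the original units is a coset $\Lambda$ as stated. In these blocks each cell of $\Lambda$ contains exactly one particle. Elsewhere the number of particles in a cell is bounded. Since $\tau'\gg L$, this gives (ii). By \eqref{good}, the mean distance between a site in these blocks and its particle is at most $CL^{51}/K\ll L^{-2}$. Markov's inequality gives (i).
\end{proof}

\begin{thmB}
Let $D\ge D_0$ and let $W$ satisfy \eqref{W}. For every $t\in[D^{1.005},\frac12D^{1.01}]$, the interval $t\le\ln u\le(1+D^{-a})t$ contains a point at which the density $\Pi'$ jumps by at least $D^{-4}$. At this point two periodic Gibbs measures coexist which are carried by sub-lattices of different indices. In particular, the model has at least $D^a$ first-order phase transitions.
\end{thmB}

\begin{proof}
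By \eqref{p}, \eqref{P} and Proposition \ref{hom},
$$D^2\Pi=p+\sigma/v_0+O(\delta),\qquad\ln u=v_0p+2\ln p-2\ln D,$$
where $\sigma$ does not depend on $u$. By convexity, the one-sided derivatives of $\Pi$ at $p$ lie between the slopes of the chords from $p$ to $p(1\pm1/K)$. As $\delta=K^{-2}$, both derivatives satisfy
\begin{equation}\label{eos}
\frac1{\Pi'}=D^2\Big(v_0+\frac{2+O(1/K)}p\Big).
\end{equation}
This is the free-volume equation of state of \cite{SW}, with an error bound.

Across the given interval, $p$ grows by the factor $1+(1+o(1))/L$. By \eqref{eos}, $1/\Pi'$ decreases by at least $D^2/(pL)=D/(\beta L)$, which is much larger than $1$.

At a point of differentiability, $\Pi'$ is the density of an ergodic Gibbs measure. By Theorem 7A it lies in one of the intervals $[1/N-e^{-L},\,1/N+e^{-L}]$, and \eqref{eos} gives $N=(v_0+o(1))D^2$. The distances between these intervals exceed $D^{-4}$. The function $\Pi'$ is monotone, and it starts and ends in different intervals. So it jumps across one of the gaps between them. At the jump, take ergodic Gibbs measures whose densities are the two one-sided derivatives. By Theorem 7A their indices differ.

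Finally, $[D^{1.005},D^{1.01}]$ contains at least $cD^a\ln D$ disjoint intervals of the stated form.
\end{proof}

\appendix
\section{Appendix: almost triangular sub-lattices of $\Z^2$}

We identify $\R^2$ with $\mathbb C$ and take $e_1=1$, $e_2=e^{2\pi i/3}$.

\begin{lemma}\label{comm}
For every real $2\times2$ matrix $A$ with $|A|\le2L^3$ there are a rotation $O$ and vectors $\epsilon_1,\epsilon_2$ of length at most $\kappa/100$ such that
$$O\big(e_j+(Ae_j+\epsilon_j)/p\big)\in D^{-1}\Z^2,\qquad j=1,2.$$
\end{lemma}

\begin{proof}
Put $\alpha_j=De_j+Ae_j/\beta$ and $\varepsilon=\kappa/(100\beta)\ge D^{-1/20}$. We need $\theta$ such that both numbers $e^{i\theta}\alpha_j$ are within $\varepsilon$ of $\Z[i]$.

Let $h\ge0$ be a smooth bump of integral $1$ on $\mathbb C^2/\Z[i]^2$, supported in the ball of radius $\varepsilon$ about $0$. Its Fourier coefficients satisfy $|\widehat h(m)|\le C(1+\varepsilon|m|)^{-6}$. With $J_0$ the Bessel function,
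$$\frac1{2\pi}\int_0^{2\pi}h(e^{i\theta}\alpha_1,e^{i\theta}\alpha_2)\,d\theta=1+\sum_{m\in\Z[i]^2\setminus\{0\}}\widehat h(m)\,J_0\big(2\pi|\bar m_1\alpha_1+\bar m_2\alpha_2|\big).$$
Since $e_2\notin\mathbb Q(i)$, the product $(\bar m_1+\bar m_2e_2)(\bar m_1+\bar m_2\bar e_2)$ is a non-zero Gaussian integer. Hence $|\bar m_1+\bar m_2e_2|\ge c/|m|$.

For $|m|\le D^{1/4}$ the argument of $J_0$ is therefore at least $cD^{3/4}$. These terms sum to $O(\varepsilon^{-4}D^{-3/8})=o(1)$. The remaining terms sum to $O\big(\varepsilon^{-4}(\varepsilon D^{1/4})^{-2}\big)=o(1)$. So the integral is positive, and the required $\theta$ exists.
\end{proof}

\end{document}
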